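\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition*}{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathfrak A}
\let\leq=\leqslant
\let\geq=\geqslant
\numberwithin{equation}{section}

\begin{document}

\title[Groups with many elements of prime order]{Finite and compact groups with many elements of a given prime order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime and $G$ a finite group in which the equation $x^p=1$ has at least $\e|G|$ solutions. It is proved that $G$ satisfies a law depending only on $p$ and $\e$. If $G$ has $d$ generators, then it has a subgroup of $(p,d,\e)$-bounded index that is nilpotent of class at most $h(p)$, where $h$ is Higman's function. A compact group in which the solutions have positive measure is shown to have an open locally nilpotent subgroup. For every prime $p$, this solves the problem of Larsen and Shalev on probabilistic identities for the word $x^p$, and proves the conjecture of L\'evai and Pyber for the exponent $p$ in finitely generated profinite groups.
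\end{abstract}
\maketitle

\section{Introduction}

For a group word $w=w(x_1,\dots ,x_k)$ and a compact (Hausdorff) group $G$, let $P_w(G)$ be the normalized Haar measure of the set of solutions of $w=1$ in $G^k$. When $G$ is finite, this is the proportion of $k$-tuples satisfying the equation. Commutators are left-normed, and $[x,\,{}_ny]$ is the Engel word with $n$ entries $y$. A quantity is \emph{$(a,b,\dots)$-bounded} if it has an upper bound depending only on $a,b,\dots$.

\begin{definition*}
A nontrivial word $w$ is a \emph{probabilistic identity} of a compact group $G$ if $P_w(G)>0$. It is a probabilistic identity of a residually finite group if it is one of the profinite completion of that group.
\end{definition*}

Larsen and Shalev \cite{ls16} showed that a finitely generated linear group with a probabilistic identity is virtually soluble. They asked whether every finitely generated residually finite group with a probabilistic identity satisfies a law \cite[Problem~3.1]{ls16}. The answer is known to be positive for the words $[x_1,\dots ,x_k]$ by a theorem of Shalev \cite{sha}; for recent work on other words see \cite{htv,pv}.

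For power words there is an earlier conjecture of L\'evai and Pyber \cite{lp}, recorded as Problem~14.53 in \cite{kou}: if $x^n$ is a probabilistic identity of a profinite group, then $x^n=1$ on a whole coset of an open subgroup. Groups with many involutions were described by Mann \cite{mann} and in \cite{lp}, and the case $n=3$ was treated in \cite{sae,as}. Mann and Mart\'{\i}nez \cite{mm} considered arbitrary $n$ when the probability is close to $1$ in terms of $n$ and the number of generators. To our knowledge, neither question had been answered for $x^p$ with any prime $p\geq 5$, even for finitely generated pro-$p$ groups.

Our main result is a probabilistic form of Kostrikin's solution of the restricted Burnside problem for prime exponent. We write $h(p)$ for Higman's function, which bounds the class of a Lie ring with a fixed-point-free automorphism of order $p$.

\begin{theorem}\label{t-main}
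Let $p$ be a prime and $G$ a finite $d$-generator group with $P_{x^p}(G)\geq\e>0$. Then
\begin{itemize}
\item[(a)] there is $x\in G$ such that $x^p=1$ and $|C_G(x)|$ is $(p,d,\e)$-bounded;
\item[(b)] $G$ has a normal subgroup of $(p,d,\e)$-bounded index that is nilpotent of class at most $h(p)$.
\end{itemize}
\end{theorem}

Conversely, if $x^p=1$, then $P_{x^p}(G)\geq 1/|C_G(x)|$. So with boundedly many generators there are many solutions exactly when there is one large conjugacy class of solutions.

\begin{corollary}\label{c-fg}
Let $p$ be a prime.
\begin{itemize}
\item[(a)] If $x^p$ is a probabilistic identity of a finitely generated profinite group $G$, then $G$ has an open conjugacy class consisting of solutions of $x^p=1$, and an open nilpotent subgroup of class at most $h(p)$.
\item[(b)] The word $x^p$ is a probabilistic identity of a finitely generated residually finite group $\Gamma$ if and only if $\Gamma$ is virtually nilpotent and has an element $t$ such that $t^p=1$ and $C_\Gamma(t)$ is finite.
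\end{itemize}
\end{corollary}

Virtual nilpotency fails for every composite exponent (Remark~\ref{r-comp}). The next two theorems need no assumption on generators. In the terminology of \cite{sha}, the first says that $x^p$ is a good word.

\begin{theorem}\label{t-law}
For every prime $p$ and every $\e>0$ there is a nontrivial law that holds in all finite groups $G$ with $P_{x^p}(G)\geq\e$.
\end{theorem}

\begin{theorem}\label{t-comp}
For every prime $p$ there are an integer $n=n(p)$ and a power $e=e(p)$ of $p$ with the following property. If $x^p$ is a probabilistic identity of a compact group $G$, then $G$ has an open normal subgroup $N$ such that $N$ is $n$-Engel, $\gamma_{h(p)+1}(N)$ has exponent dividing $e$, and $x^e=1$ for all $x$ in some coset of $N$.
\end{theorem}

Such a subgroup $N$ is locally nilpotent by \cite{wz,med}. We do not obtain $e=p$ on the coset, so the L\'evai--Pyber conjecture for prime exponents is proved here in its exact form only for finitely generated groups.

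For pro-$p$ groups the method applies to many other words. Let $\A_p\A_p$ be the variety of extensions of elementary abelian $p$-groups by elementary abelian $p$-groups.

\begin{theorem}\label{t-prop}
Let $w$ be a word that is not a law of $\A_p\A_p$. If $w$ is a probabilistic identity of a pro-$p$ group $G$, then an open subgroup of $G$ satisfies an Engel law. If in addition $G$ is finitely generated, then $G$ is virtually nilpotent.
\end{theorem}

This covers the words $[x,\,{}_ny]$ with $n\leq p$; the problem for Engel words in pro-$p$ groups is discussed in \cite{htv}. It also covers any given word outside the second derived subgroup of the free group, for all but finitely many $p$ (Remark~\ref{r-words}).

The plan of the proof comes from the work of Khukhro and Shumyatsky \cite{ks} on countable right Engel sinks, which builds on that of Wilson and Zelmanov \cite{wz}. They use the Baire category theorem to obtain an equation on a coset of an open subgroup, read it in a graded Lie algebra, and apply Zelmanov's theorem. A closed set of positive measure may have empty interior, so here the equation holds only on most of a coset. This suffices, because each Lie relation is derived from a fixed number of instances of the equation. The coset representatives enter the relation as unipotent operators, and we remove them by a second grading. That step is related to Khukhro's results on splitting automorphisms and on groups with operators \cite{kh86,kh93}, where the identity holds on the entire coset.

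Arbitrary finite groups are reduced to $p$-groups by a transfer argument, which gives an approximate version of the Hughes--Thompson--Kegel theorem \cite{ht,keg}. Comparing the probabilities in successive quotients then yields a normal series of bounded length. Theorem~\ref{t-main} is proved by descending this series. Compact groups are treated last, through finite subgroups of their Lie quotients.

\section{Preliminaries}

We write $H^m$ for the subgroup generated by the $m$th powers in $H$, except that $G^k$ and $N^k$ denote direct powers when $k$ is the number of variables of a word. If $N$ is a normal subgroup of a finite group $G$ and $a\in G^k$, then the \emph{density} of the coset $aN^k$ is the proportion of its elements that satisfy $w=1$. Density cannot decrease on passing to a quotient of $G$. If $M\leq N$ is also normal, then by averaging some coset of $M^k$ inside $aN^k$ has at least the density of $aN^k$. Both facts will be used without comment.

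By compactness and regularity of Haar measure, the measure of the intersection of a downward directed family of closed sets is the infimum of their measures. This gives our substitute for the Baire category theorem.

\begin{lemma}\label{l-dens}
Let $G$ be a profinite group, $X\subseteq G^k$ a closed set of positive measure, and $\delta>0$. Then there are an open normal subgroup $N$ and $a\in G^k$ such that $\mu(X\cap aN^k)>(1-\delta)\mu(N^k)$.
\end{lemma}

\begin{proof}
Since $X=\bigcap_NXN^k$, we can choose $N$ with $\mu(X)>(1-\delta)\mu(XN^k)$. Now average over the cosets contained in $XN^k$.
\end{proof}

If $x$ is an automorphism of a finite group $H$ and $A$ is an invariant normal subgroup, then
\begin{equation}\label{e-cent}
|C_{H/A}(x)|\leq |C_H(x)|\leq |C_A(x)|\,|C_{H/A}(x)|.
\end{equation}
If $x$ is an element with $x^p=1$ normalizing an abelian subgroup $A$, then
\begin{equation}\label{e-norm}
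(xa)^p=a\nu\quad\text{for } a\in A,\qquad\text{where }\nu=1+x+\dots+x^{p-1}.
\end{equation}
Hence for the word $x^p$ the coset $xA$ has density $1/|A\nu|$.

We denote by $L(N)=\bigoplus_i\gamma_i(N)/\gamma_{i+1}(N)$ the associated Lie ring of a group $N$. The following known results will be needed.

\begin{theorem}[Zelmanov \cite{z90,z91}]\label{t-z}
A finitely generated Lie algebra over $\F_p$ satisfying an Engel identity is nilpotent. The order of a finite $d$-generator $p$-group of exponent $e$ is $(d,e)$-bounded.
\end{theorem}

\begin{theorem}[Higman, Kreknin, Kostrikin; see {\cite[Ch.~4]{khb}}]\label{t-h}
If $\varphi$ is an automorphism of a Lie ring $L$ with $\varphi^p=1$, then $p^{h(p)+1}\gamma_{h(p)+1}(L)$ lies in the ideal generated by $C_L(\varphi)$.
\end{theorem}

\begin{theorem}[Burns and Medvedev \cite{bm}]\label{t-bm}
For every $n$ there are $c$ and $m$ such that $\gamma_{c+1}(H)^m=1$ for every finite $n$-Engel group $H$.
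\end{theorem}

The last two results depend on the classification of finite simple groups. They are not needed for Theorems~\ref{t-comp} and~\ref{t-prop}.

\begin{theorem}[Larsen and Shalev \cite{ls18}]\label{t-ls}
If $w$ is a nontrivial word and $G$ is a finite group with $P_w(G)\geq\e>0$, then the non-abelian composition factors of $G$ have $(w,\e)$-bounded order.
\end{theorem}

\begin{theorem}[Fong \cite{fong}, Hartley and Meixner \cite{hm}, Pettet \cite{pet}, Khukhro \cite{kh90}]\label{t-ar}
If a finite group has an element $x$ with $x^p=1$ and centralizer of order $m$, then it has a normal subgroup of $(p,m)$-bounded index that is nilpotent of $p$-bounded class.
\end{theorem}

\section{Pro-$p$ groups}

Throughout this section $w=w(x_1,\dots ,x_k)$ is a word that is not a law of $\A_p\A_p$. We first produce groups in which $w$ fails and commutators are easy to compute.

For $s\geq0$ let $A_s=\F_p[t_1,\dots ,t_s]/(t_1^2,\dots ,t_s^2)$. The units $z_i=1+t_i$ generate an elementary abelian $p$-group $T_s$. Put $W_s=A_s\rtimes T_s$, and let $z_0$ be the element $1$ of the additive group $A_s$. Then $W_s=\langle z_0,\dots ,z_s\rangle$ and $\gamma_{s+2}(W_s)=1$. For every permutation $\sigma$ of $1,\dots ,s$ we have
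\begin{equation}\label{e-top}
[z_0,z_{\sigma(1)},\dots ,z_{\sigma(s)}]=t_1\cdots t_s\in A_s,
\end{equation}
which is an element of order $p$.

\begin{lemma}\label{l-w}
The word $w$ is not a law of $W_s$ for some $s$.
\end{lemma}

\begin{proof}
A finite group in $\A_p\A_p$ embeds in a wreath product of two elementary abelian $p$-groups, and hence in a direct power of some $C_p\wr (C_p)^r$. So $w$ fails in a group of the last form. Let $s=r(p-1)$. Divide $z_1,\dots ,z_s$ into $r$ blocks of size $p-1$, and let $g_j$ be the product of the $j$th block. Then
$$
\prod_j(g_j-1)^{p-1}=((p-1)!)^r\,t_1\cdots t_s\ne0 .
$$
Thus the homomorphism $\F_p[(C_p)^r]\to A_s$ sending the generators to the $g_j$ is nonzero on the unique minimal ideal. It is therefore injective, and $C_p\wr (C_p)^r$ embeds in $W_s$.
\end{proof}

\begin{remark}\label{r-words}
In $W_{p-1}$ we have $(z_1\cdots z_{p-1}z_0)^p=(p-1)!\,t_1\cdots t_{p-1}\neq0$. In $W_n$ we have
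$$
[z_n,\,{}_n(z_1\cdots z_{n-1}z_0)]=-(n-1)!\,t_1\cdots t_n,
$$
which is nonzero for $n\leq p$. So $x^p$ and these Engel words satisfy our hypothesis. By the Magnus embedding, a word outside the second derived subgroup of the free group fails in some $\Z\wr\Z^r$, and hence in $C_p\wr(C_p)^r$ for all large $p$.
\end{remark}

From now on $s$ is the least integer given by Lemma~\ref{l-w}, and $\delta=2^{-s-1}$. We linearize $w$ by Higman's device of deleting variables, keeping the coset representatives as parameters.

\begin{lemma}\label{l-lin}
Let $N$ be a normal subgroup of a finite $p$-group $G$, and suppose that $aN^k$ has density greater than $1-\delta$. Then $L=L(N)/pL(N)$ satisfies an identity
\begin{equation}\label{e-op}
\sum_j m_j\,[X_0g_{j0},\,X_{\sigma_j(1)}g_{j1},\,\dots ,\,X_{\sigma_j(s)}g_{js}]=0,
\end{equation}
where $g_{ji}\in G$, the $\sigma_j$ are permutations of $1,\dots ,s$, and the $m_j$ are integers whose sum is not divisible by $p$.
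\end{lemma}

\begin{proof}
Let $E$ be the free group on $\alpha_1,\dots ,\alpha_k,y_0,\dots ,y_s$. Let $\psi\colon E\to W_s$ send each $\alpha_i$ to the identity element and $y_i$ to $z_i$. Choose words $u_1,\dots ,u_k$ in $y_0,\dots ,y_s$ with $\psi(w(u_1,\dots ,u_k))\ne1$. Let $\pi_i$ be the endomorphism of $E$ that deletes $y_i$ and fixes the other generators. Define
$$
f_{-1}=w(\alpha_1u_1,\dots ,\alpha_ku_k),\qquad f_i=f_{i-1}\,\pi_i(f_{i-1})^{-1},\qquad f=f_s .
$$
The $\pi_i$ are commuting idempotents, so $\pi_i(f)=1$ for all $i$. Moreover, $f$ is a product of factors
\begin{equation}\label{e-fac}
w\bigl(\alpha_1\pi_S(u_1),\dots ,\alpha_k\pi_S(u_k)\bigr)^{\pm1},\qquad \pi_S=\prod_{i\in S}\pi_i,
\end{equation}
one for each of the $2^{s+1}$ subsets $S\subseteq\{0,\dots ,s\}$.

A proper subset of $\{z_0,\dots ,z_s\}$ generates a group satisfying the law $w=1$. This is trivial for $s=0$. For $s\geq1$ that group lies in a copy of $W_{s-1}$ or in $T_s$, a direct power of $W_0$, and the minimality of $s$ applies. Hence $\psi$ kills the factors \eqref{e-fac} with $S\ne\varnothing$, and $\psi(f)\ne1$.

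The normal closure $M$ of $y_0,\dots ,y_s$ contains $f$ and is generated by the elements $y_i^{\beta}$ with $\beta\in\langle\alpha_1,\dots ,\alpha_k\rangle$. Call a simple commutator in these generators \emph{full} if every index $0,\dots ,s$ occurs among its entries. Each $\pi_i$ kills every full commutator. On $\gamma_l(M)/\gamma_{l+1}(M)$ the operator $\prod_i(1-\pi_i)$ fixes the full commutators of weight $l$ and annihilates the others. So an element of $\gamma_l(M)$ killed by all the $\pi_i$ is congruent modulo $\gamma_{l+1}(M)$ to a product of powers of full commutators of weight $l$. After division by this product it is still killed by all the $\pi_i$.

Apply this repeatedly to $f$. There are no full commutators of weight less than $s+1$. In weight $s+1$ the Jacobi identity lets us use only those beginning with the index $0$. Thus, for every $l\geq s+2$,
\begin{equation}\label{e-exp}
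f\equiv\prod_j\bigl[y_0^{\beta_{j0}},y_{\sigma_j(1)}^{\beta_{j1}},\dots ,y_{\sigma_j(s)}^{\beta_{js}}\bigr]^{m_j}\cdot\rho_l\pmod{\gamma_l(M)},
\end{equation}
where the first product does not depend on $l$, and $\rho_l$ is a product of powers of full commutators of weight at least $s+2$. Applying $\psi$ and using \eqref{e-top}, we see that $p\nmid\sum_jm_j$.

Now take any $v_i\in\gamma_{d_i}(N)$ for $0\leq i\leq s$, and put $D=\sum_id_i$. Substitute $y_i=v_i$ and $(\alpha_1,\dots ,\alpha_k)=b$, with $b$ chosen uniformly from $aN^k$. The argument of each factor \eqref{e-fac} is the translate of $b$ by a fixed element of $N^k$. So each factor is nontrivial with probability less than $2^{-s-1}$, and $f$ takes the value $1$ for some $b$.

This substitution maps $M$ into $N$ and $\rho_l$ into $\gamma_{D+1}(N)$. Take $l=D+1$ in \eqref{e-exp}. We obtain \eqref{e-op} for the homogeneous elements $X_i$ represented by the $v_i$, with the operators $\beta_{ji}(b)$. Since $N$ acts trivially on $L$, these coincide with the operators $g_{ji}=\beta_{ji}(a)$, which do not depend on the $v_i$. By multilinearity \eqref{e-op} holds throughout $L$.
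\end{proof}

\begin{proposition}\label{p-class}
Under the hypotheses of Lemma~\ref{l-lin}, if $N$ can be generated by $d$ elements, then its class is $(w,p,d)$-bounded.
\end{proposition}

\begin{proof}
Write $L=\bigoplus_iL_i$; this algebra is generated by $L_1$, and $\dim L_1\leq d$. If $s=0$, then $L=0$ by \eqref{e-op}, so let $s\geq1$. The augmentation ideal $I$ of $\F_pG$ is nilpotent. Let $L^{[j]}$ be the span of all Lie products of elements $v_1\in L_1I^{j_1},\dots ,v_r\in L_1I^{j_r}$ with $r\geq1$ and $j_1+\dots+j_r\geq j$. These are homogeneous subspaces, $L^{[0]}=L$, and $L^{[j]}=0$ for large $j$. We have
$$
[L^{[i]},L^{[j]}]\subseteq L^{[i+j]},\qquad L^{[j]}(g-1)\subseteq L^{[j+1]}\quad\text{for }g\in G .
$$
The second inclusion follows on writing $v_ig=v_i+v_i(g-1)$ in a product.

The Lie algebra $\bar L=\bigoplus_jL^{[j]}/L^{[j+1]}$ inherits the grading of $L$. Its component of degree $i$ has dimension $\dim L_i$, and it is generated in degree $1$. The group $G$ acts trivially on $\bar L$. Therefore \eqref{e-op} shows that $\bar L$ satisfies the ordinary multilinear identity
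$$
\sum_jm_j[X_0,X_{\sigma_j(1)},\dots ,X_{\sigma_j(s)}]=0 .
$$
Putting $X_1=\dots=X_s$, we find that $\bar L$ is $s$-Engel. By Theorem~\ref{t-z} the free $d$-generator $s$-Engel Lie algebra over $\F_p$ is nilpotent, say of class $c$. Then $L_{c+1}=0$, whence $\gamma_{c+1}(N)=\gamma_{c+2}(N)=1$.
\end{proof}

We next remove the restriction on generators by passing to a random subgroup.

\begin{proposition}\label{p-eng}
Under the hypotheses of Lemma~\ref{l-lin}, if $|G:N|\leq r$, then $N$ is $n$-Engel for a $(w,p,r)$-bounded number $n$.
\end{proposition}

\begin{proof}
Fix $v_1,v_2\in N$, and let $E$ now be free on $\alpha_1,\dots ,\alpha_k,y_1,y_2$. For $b\in aN^k$ define $\theta_b\colon E\to G$ by $\alpha_i\mapsto b_i$ and $y_j\mapsto v_j$. Let $R$ consist of the elements of $\theta_a^{-1}(N)$ in which the exponent sum of each $\alpha_i$ is divisible by $p$. It is a normal subgroup of index at most $rp^k$, so it has at most $d=(k+2)rp^k$ generators. The group $M_b=\theta_b(R)$ lies in $N$, is normal in $\theta_b(E)$, and contains $v_1,v_2$.

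For $\rho=(\rho_1,\dots ,\rho_k)\in R^k$ consider the map
$$
T_\rho\colon aN^k\to aN^k,\qquad b\mapsto\bigl(b_1\theta_b(\rho_1),\dots ,b_k\theta_b(\rho_k)\bigr).
$$
We claim that it is a permutation. Given $b\ne b'$, take a chief factor $Z/Z_1$ of $G$ such that $b,b'$ agree modulo $Z$ but not modulo $Z_1$. This factor is central of order $p$. The condition on exponent sums gives $\theta_b(\rho_i)\equiv\theta_{b'}(\rho_i)\pmod{Z_1}$ for all $i$, and so $T_\rho(b)\ne T_\rho(b')$.

The map $T_\rho$ depends only on the images of the $\rho_i$ in the finite group $R/(R\cap\bigcap_b\ker\theta_b)$. Choose these images and $b$ independently and uniformly. By the claim, $T_\rho(b)$ is uniform in $aN^k$, so it satisfies $w=1$ with probability greater than $1-\delta$. For fixed $b$ it is uniform in $bM_b^k$. Hence $bM_b^k$ has density greater than $1-\delta$ for some $b$. Proposition~\ref{p-class}, applied in $\theta_b(E)$, bounds the class of $M_b$, and thus that of $\langle v_1,v_2\rangle$.
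\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-prop}]
Apply Lemma~\ref{l-dens} to the set of solutions of $w=1$, obtaining a coset $aN^k$. Its image in every finite continuous quotient of $G$ has density greater than $1-\delta$. By Proposition~\ref{p-eng} the group $N$ satisfies an Engel law. If $G$ is finitely generated, then so is $N$, and $N$ is nilpotent by Proposition~\ref{p-class}.
\end{proof}

\section{Finite groups}

In the rest of the paper the word is $x^p$, a \emph{solution} is an element $x$ with $x^p=1$, and $h=h(p)$. When the density equals $1$, the following statement is the Hughes--Thompson--Kegel theorem.

\begin{proposition}\label{p-nil}
Let $N$ be a normal subgroup of a finite group $G$. If some coset $tN$ has density greater than $1-1/(2p)$, then $N$ is nilpotent.
\end{proposition}

\begin{proof}
We may assume that $t$ is a solution and $G=N\langle t\rangle$. Let $P$ be a Sylow $p$-subgroup containing $t$, and put $P_0=P\cap N$, so that $P\cap tN=tP_0$. Let $\chi(x)$ be the number of right cosets of $P$ fixed by $x$. The set $tN$ is invariant under conjugation. Counting fixed points gives
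$$
\sum_{x\in tN}\chi(x)=|G:P|\,|tP_0|=|N|.
$$
Every solution has $\chi(x)\geq1$ by Sylow's theorem. Let $\lambda$ be the density of $tN$, and $Y$ the set of solutions in $tN$ with $\chi(x)=1$. Then $|N|\geq|Y|+2(\lambda|N|-|Y|)$, so $|Y|>(1-1/p)|N|$. Each element of $Y$ fixes one point, and each point is fixed by $|Y\cap P|$ elements of $Y$. Hence $X=Y\cap P$ satisfies
\begin{equation}\label{e-x}
|X|>(1-1/p)\,|tP_0|.
\end{equation}
In particular, $X$ contains more than half of $tP_0$, and so generates $P$.

Let $\tau\colon G\to P/P'$ be the transfer. An element $x\in X$ fixes the coset $P$, and all its other orbits have length $p$. In the usual formula for $\tau(x)$ these orbits contribute conjugates of $x^p=1$. So $\tau(x)=xP'$ for $x\in X$, and therefore for all $x\in P$. Thus $P\cap\ker\tau=P'\leq\Phi(P)$. By Tate's theorem \cite[Satz~IV.4.7]{hup}, a normal subgroup meeting $P$ inside $\Phi(P)$ has a normal $p$-complement. Since $G/\ker\tau$ is a $p$-group, $G$ has a normal $p$-complement $K$, and $N=KP_0$.

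Now $\chi(x)=|C_K(x)|$ for $x\in P$. So the elements of $X$ act on $K$ without nontrivial fixed points, and $K$ is nilpotent by Thompson's theorem on fixed-point-free automorphisms of prime order \cite{tho}.

Suppose that $[K,P_0]\ne1$. Then $P_0$ acts nontrivially on $V=Q/\Phi(Q)$ for some Sylow subgroup $Q$ of $K$. Extend scalars to an algebraically closed field, and choose an irreducible summand $U$ of this $P$-module on which $P_0$ acts nontrivially. The image of $P_0$ in $GL(U)$ meets the centre of the image of $P$ nontrivially. So some $z\in P_0$ acts on $U$ as a scalar of order $p$. By \eqref{e-x}, the $p$ subsets $Xz^{-i}$ of $tP_0$, for $0\leq i<p$, have a common element $x$. The eigenvalues of $x$ on $U$ are $p$th roots of unity, so some $xz^i\in X$ has eigenvalue $1$. This element has a nontrivial fixed point in $V$, and hence in $K$ by coprimeness, a contradiction. Thus $N=K\times P_0$.
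\end{proof}

\begin{proposition}\label{p-str}
There are an integer $n=n(p)$ and a power $e=e(p)$ of $p$ such that the following holds. If $N$ is a normal subgroup of a finite group $G$ and $tN$ has density greater than $1-2^{-p}$, then $N$ is $n$-Engel, $\gamma_{h+1}(N)^e=1$, and $x^e=1$ for all $x\in tN$.
\end{proposition}

\begin{proof}
Again let $t^p=1$ and $G=N\langle t\rangle$. Since $2^p\geq2p$, Proposition~\ref{p-nil} gives $N=K\times P_0$, with $K$ a nilpotent $p'$-group and $P_0$ a $p$-group. For the word $x^p$ we have $s\leq p-1$ by Remark~\ref{r-words}. So Proposition~\ref{p-eng} applies to $G/K$ with $r=p$, and $P_0$ satisfies an Engel law depending only on $p$. By Theorem~\ref{t-bm} there is a $p$-bounded $c\geq h$ such that $\gamma_{c+1}(P_0)$ has $p$-bounded exponent.

Let $A=\gamma_i(N)/\gamma_{i+1}(N)$. The image of $tN$ in $G/\gamma_{i+1}(N)$ contains a coset $xA$ of density greater than $1/2$, where we take $x$ to be a solution. By \eqref{e-norm} we have $A\nu=1$. All elements of $tN$ act on $A$ in the same way, and $\nu$ raises fixed points to the $p$th power. Therefore
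\begin{equation}\label{e-fix}
p\,C_{L(N)}(x)=0\qquad\text{for all }x\in tN .
\end{equation}
By Theorem~\ref{t-h} the factors $\gamma_i(N)/\gamma_{i+1}(N)$ with $i>h$ have exponent dividing $p^{h+2}$. So $K$ has class at most $h$, which gives the Engel law for $N$. It also follows that $\gamma_{h+1}(N)=\gamma_{h+1}(P_0)$ is a $p$-group of $p$-bounded exponent.

Finally, let $x\in tN$. Then $x^p\in N$. If a power of $x$ lies in $\gamma_i(N)$, then its $p$th power lies in $\gamma_{i+1}(N)$ by \eqref{e-fix}. Hence $x^{p^{h+1}}\in\gamma_{h+1}(N)$, and the last assertion follows.
\end{proof}

We now pass from density close to $1$ to an arbitrary positive probability.

\begin{proposition}\label{p-ser}
A finite group $G$ with $P_{x^p}(G)\geq\e>0$ has a series of normal subgroups of $(p,\e)$-bounded length in which every factor is
\begin{itemize}
\item[(i)] abelian, or
\item[(ii)] a $p$-group of exponent dividing $e(p)$, or
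\item[(iii)] a direct product of non-abelian simple groups of $(p,\e)$-bounded order.
\end{itemize}
\end{proposition}

\begin{proof}
For a finite group $H$ put $H^*=\gamma_{h+1}(H)^{e(p)}$. Let $J(H)$ be the intersection of the maximal normal subgroups of $H$, with $J(1)=1$. Then $H/J(H)$ is a direct product of simple groups, and $J(H)<H$ when $H\neq1$. Define
$$
G_0=G,\qquad G_{j+1}=J(G_j^*),\qquad \mu_j=P_{x^p}(G/G_j).
$$
By Theorem~\ref{t-ls}, each $G_j/G_{j+1}$ has a characteristic series of length at most $h+3$ with factors of the required kinds.

Choose $l$ with $(1-2^{-p})^l<\e$. Since $\mu_0=1$ and $\mu_l\geq\e$, there is $j<l$ with $\mu_{j+1}/\mu_j>1-2^{-p}$. This ratio is the average density of those cosets of $G_j/G_{j+1}$ that are solutions in $G/G_j$. So Proposition~\ref{p-str} applies to $G_j/G_{j+1}$, and $G_j^*\leq G_{j+1}=J(G_j^*)$. Hence $G_j^*=1$ and $G_l=1$.
\end{proof}

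\begin{proof}[Proof of Theorem~\ref{t-law}]
By Proposition~\ref{p-ser} there are $l$ and $m$, depending only on $p$ and $\e$, such that $G$ has a normal series of length $l$ whose factors are abelian or of exponent dividing $m$. Put $v_0=x$ and $v_{i+1}=[v_i,v_i']^m$, where $v_i'$ is a copy of $v_i$ in new variables. Then $v_l$ is a nontrivial word and a law of $G$.
\end{proof}

\section{Finitely generated groups}

To prove Theorem~\ref{t-main} we need to bound the dimensions of certain modules arising from Proposition~\ref{p-ser}. We shall use the following consequence of the multilinearity of commutators of weight $c$: if $N$ is nilpotent of class at most $c$, then
\begin{equation}\label{e-pow}
\gamma_c(N^q)\leq\gamma_c(N)^q\qquad\text{for all } q\geq1 .
\end{equation}
Also, $|N:N^q|$ is bounded in terms of $c$, $q$ and the number of generators of $N$.

\begin{lemma}\label{l-mod}
Let $H$ be a finite group with an $m$-generator normal nilpotent subgroup $N$ of class at most $c$ and index at most $m$. Let $x\in H$ be a solution with $|C_H(x)|\leq m$. Suppose that $V$ is an $m$-generator $\F_pH$-module on which $\nu=1+x+\dots+x^{p-1}$ has rank at most $m$. Then $\dim V$ is $(p,c,m)$-bounded.
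\end{lemma}

\begin{proof}
We use induction on $c$. If $c=0$, then $\dim V\leq m^2$. Let $c\geq1$, and put $Z=\gamma_c(N)$, $q=m!$ and $Y=Z^q$. For $1\leq i<p$ the endomorphism $z\mapsto z^{-1}z^{x^i}$ of $Z$ has kernel $C_Z(x)$. So its image has index at most $m$ and contains $Y$. Given $y\in Y$, choose $z_i\in Z$ with $z_i^{-1}z_i^{x^i}=y$.

We eliminate the powers of $x$ from $\nu$ as in Dedekind's proof of the independence of characters. For $\alpha=\sum_{j=0}^{p-1}x^j\alpha_j$ with $\alpha_j\in\F_pZ$, put
$$
\Delta_i(\alpha)=z_i\alpha-\alpha z_i^{x^i}=\sum_{j=0}^{p-1}x^j\alpha_j\bigl(z_i^{x^j}-z_i^{x^i}\bigr).
$$
This operation removes the term with $j=i$ and at most doubles the rank on $V$. We have
$$
\Delta_1\cdots\Delta_{p-1}(\nu)=\prod_{i=1}^{p-1}\bigl(z_i-z_i^{x^i}\bigr)=z_1\cdots z_{p-1}(1-y)^{p-1}.
$$
Thus $(y-1)^{p-1}$ has rank at most $2^{p-1}m$ for every $y\in Y$.

The group $Y$ is generated by elements $y_1,\dots ,y_r$, where $r=m^c$. Let $I$ be the augmentation ideal of $\F_pY$. Then $V_i=VI^i$ is an $H$-submodule, equal to the sum of the images of the monomials of degree $i$ in the $y_j-1$. A monomial of degree $r(p-1)$ is divisible by some $(y_j-1)^{p-1}$, so $\dim V_{r(p-1)}\leq2^{p-1}rm$.

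As an $N$-module, $V$ has at most $m^2$ generators, and the monomials commute with $N$. So each $V_i/V_{i+1}$ with $i<r(p-1)$ is a module for $H/Y$ with boundedly many generators, on which $\nu$ has rank at most $m$. By \eqref{e-cent} we have $|C_{H/Y}(x)|\leq m$. The normal subgroup $N^q/Y$ of $H/Y$ has bounded index and boundedly many generators, and its class is at most $c-1$ by \eqref{e-pow}. By induction all these modules $V_i/V_{i+1}$ have bounded dimension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
Here ``bounded'' means $(p,d,\e)$-bounded. Let
$$
G=A_0\geq A_1\geq\dots\geq A_l=1
$$
be the series of Proposition~\ref{p-ser}, with $l\geq1$, and put $\eta=\e/(2l)$. For each $i<l$, at most $\eta|G|$ solutions $x\in G$ are such that the coset $xA_i/A_{i+1}$ has density less than $\eta$. So we can fix a solution $x$ for which all $l$ of these cosets have density at least $\eta$.

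(a) We show by induction on $i$ that $|C_{G/A_i}(x)|$ is bounded, the case $i=0$ being trivial. For the inductive step, factor out $A_{i+1}$ and write $A=A_i$ and $H=G/A$. We know that $|C_H(x)|$ is bounded, and by \eqref{e-cent} it suffices to bound $|C_A(x)|$.

Suppose that $A$ is of type (iii). Write $A=M_1\times\dots\times M_r$, where each $M_j$ is the product of one $\langle x\rangle$-orbit of simple factors. The density of $xA$ is the product of the densities of the cosets $xM_j$. By Proposition~\ref{p-nil} applied in $M_j\langle x\rangle$, we get $\eta\leq(1-1/(2p))^r$. So $r$ is bounded. Each $M_j$ has at most $p$ simple factors, and therefore $|A|$ is bounded.

Now let $A$ be of type (i) or (ii). By Theorem~\ref{t-ar}, $H$ has a normal nilpotent subgroup of bounded index and bounded class. This subgroup has boundedly many generators, and hence a series of bounded length with cyclic factors. So $H$ has a presentation with boundedly many generators and relations. Since $G$ has $d$ generators, $A$ is the normal closure of boundedly many elements. Thus $V=A/A'A^p$ is an $\F_pH$-module with boundedly many generators. By \eqref{e-norm} we have $|V\nu|\leq1/\eta$, and Lemma~\ref{l-mod} bounds $|V|$.

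In case (ii) it follows that $A$ has boundedly many generators, so $|A|$ is bounded by Theorem~\ref{t-z}. In case (i) consider the restriction of $\nu$ to $C_A(x)$, which is the $p$th power map. Its image has order at most $|A\nu|\leq1/\eta$, and its kernel has order at most $|A/A^p|=|V|$. So $|C_A(x)|$ is bounded.

(b) Put $m=|C_G(x)|$. By Theorem~\ref{t-ar} there is a normal subgroup $N$ of bounded index that is nilpotent of $p$-bounded class $c$. Suppose that $c>h$. By \eqref{e-cent} the integer $m!$ annihilates $C_{L(N)}(x)$. Theorem~\ref{t-h} gives $\gamma_c(N)^q=1$ for $q=m!\,p^{h+1}$. Then $N^q$ is a normal subgroup of bounded index in $G$, of class at most $c-1$ by \eqref{e-pow}. After at most $c-h$ such steps the class is at most $h$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-fg}]
(a) Theorem~\ref{t-main} applies to all finite continuous quotients of $G$ with the same $d$ and $\e$. Let $m$ be a common bound for its two parts. By \eqref{e-cent}, the sets of solutions in $G/N$ with centralizer of order at most $m$ form an inverse system of non-empty finite sets. So there is a solution $x\in G$ with $|C_{G/N}(x)|\leq m$ for every open normal subgroup $N$. In particular, $|C_G(x)|\leq m$.

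Choose $N$ with $|C_{G/N}(x)|$ maximal. For an open normal subgroup $M\leq N$, the open and closed sets $x^GM\subseteq x^GN$ both have measure $1/|C_{G/N}(x)|$, so they are equal. As $x^G$ is closed, $x^G=x^GN$ is open.

The intersection of the finitely many open subgroups of index at most $m$ is open. Its image in every finite continuous quotient of $G$ has class at most $h$, so it has class at most $h$ itself.

(b) If $x^p$ is a probabilistic identity of $\Gamma$, apply (a) to the profinite completion and take $t\in\Gamma\cap x^G$.

Conversely, let $N$ be a torsion-free nilpotent normal subgroup of finite index in $\Gamma$. Then $C_N(t)=1$, so $t$ has no eigenvalue $1$ on the rational Mal'cev Lie algebra of $N$. Hence it has no nontrivial fixed points on the upper central factors of $N$. For $u\in N$ the element $tu$ acts on these factors as $t$ does, and it centralizes $(tu)^p\in N$. So $(tu)^p=1$. The closure of $tN$ is therefore an open set of solutions in the completion.
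\end{proof}

\begin{remark}\label{r-comp}
Suppose that $pq$ divides $n$, where $p$ and $q$ are primes, possibly equal. Let $\zeta$ be a primitive $p$th root of unity, and put $D=\Z_p[\zeta]\rtimes\langle\zeta\rangle$ and $G=\F_q[[D]]\rtimes D$. Every element of $D$ outside $\Z_p[\zeta]$ has order $p$, so $P_{x^n}(G)\geq1-1/p$. The profinite group $G$ has three generators and is not virtually nilpotent.
\end{remark}

\section{Compact groups}

Let $G$ be a compact group with identity component $G^\circ$. The closed normal subgroups $K$ for which $G/K$ is a Lie group form a downward directed family with trivial intersection, and $G^\circ K/K$ is the identity component of $G/K$; see \cite{hof}. We first discard the solutions that do not fill a component.

\begin{lemma}\label{l-con}
The closed set $X=\{x\in G\mid (xu)^p=1\text{ for all }u\in G^\circ\}$ has measure $P_{x^p}(G)$.
\end{lemma}

\begin{proof}
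For $K$ as above put
$$
E_K=\{x\in G\mid x^p\in K\},\qquad X_K=\{x\in G\mid xG^\circ\subseteq E_K\}.
$$
The power map of $G/K$ is real analytic. So each component of $G/K$ either consists of solutions or meets the set of solutions in a null set. Hence $\mu(X_K)=\mu(E_K)$. The closed sets $X_K$ intersect in $X$, and the closed sets $E_K$ intersect in the set of all solutions. It remains to take infima.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-comp}]
Let $n$ and $e$ be as in Proposition~\ref{p-str}. Apply Lemma~\ref{l-dens} to the image of $X$ in the profinite group $G/G^\circ$. We obtain an open normal subgroup $N$ of $G$ and $t\in X$ with
\begin{equation}\label{e-comp}
\mu(X\cap tN)>(1-2^{-p})\mu(N).
\end{equation}
The required properties of $N$ and $tN$ are families of equations, so they can be checked in the Lie quotients. The inequality \eqref{e-comp} passes to these quotients. We may therefore assume that $G$ is a Lie group.

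If $u\in G^\circ$ commutes with $t$, then $u^p=(tu)^p=1$. So $t$ fixes no nonzero vector of the Lie algebra of $G$, and this algebra is nilpotent by Theorem~\ref{t-h}. Thus $T=G^\circ$ is a torus.

Write $T[r]$ for the finite subgroup of elements of $T$ of order dividing $r$. The class of the extension $G$ in $H^2(G/T,T)$ is annihilated by $r=|G/T|$. Since $T$ is divisible, it comes from $H^2(G/T,T[r])$. Hence $G=FT$ for some finite subgroup $F$. The finite subgroups $F_m=F\,T[m!]$ form an ascending chain with dense union, and each of them meets all components of $G$ in equally many points. By \eqref{e-comp}, the coset $F_m\cap tN$ of the normal subgroup $F_m\cap N$ has density greater than $1-2^{-p}$.

Proposition~\ref{p-str} now gives the required equations on $F_m\cap N$ and $F_m\cap tN$ for every $m$. The unions of these sets are dense in $N$ and $tN$, respectively, and the theorem follows by continuity.
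\end{proof}

\end{document}
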